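\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\lis}{\operatorname{lis}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spn}{\operatorname{sp}}
\newcommand{\Est}{\textsc{Estimate}}
\newcommand{\cB}{\mathcal B}

\title{Fully polynomial estimation of the Ulam distance\\ and the longest increasing subsequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A tolerant tester estimates how far a large object is from having a property, while reading very little of it. The most basic instance for permutations is to estimate the Ulam distance to the identity, or equivalently the length of the longest increasing subsequence. Saks and Seshadhri showed that this length can be found to within $\epsilon n$ using $(1/\epsilon)^{O(1/\epsilon)}(\log n)^{O(1)}$ queries.

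We prove that $(\epsilon^{-1}\log n)^{O(1)}$ queries and time suffice. This gives a fully polynomial tolerant tester for sortedness. It also gives $(1+\epsilon)$-approximations to the Ulam distance and to the length of the longest increasing subsequence, in time polynomial in $\log n$, $1/\epsilon$ and the reciprocal of the normalized answer.
\end{abstract}

\section{Introduction}

When an input is too large to be read even once, we can still hope to learn something about it from a few well chosen queries. Property testing, introduced by Rubinfeld and Sudan \cite{RS} and by Goldreich, Goldwasser, and Ron \cite{GGR}, asks how many queries are needed to tell an object with a given property from one that is $\epsilon$-far from it. Tolerant testing, introduced by Parnas, Ron, and Rubinfeld \cite{PRR}, asks for the distance to the property to within $\epsilon$. Many such problems can be solved with little or no dependence on the size of the input, but with a very large dependence on $\epsilon$. A central question is when this dependence can be made polynomial.

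For permutations, the answer depends on the metric; see Diaconis \cite{D} for the classical choices. Klimo\v sov\'a and Kr\'al' \cite{KK} proved that hereditary properties are testable in Kendall's tau distance. Fox and Wei \cite{FW} obtained a universal polynomial bound for long permutations in the rectangular and earth mover's distances. These metrics only see the large-scale shape of a permutation. In all of them, $2,1,4,3,6,5,\dots$ is very close to the identity. In this paper we work with a metric which is sensitive to disorder at every scale.

\begin{dfn}[Ulam distance]
The \emph{Ulam distance} $U(\pi,\sigma)$ between permutations of length $n$ is $1/n$ times the least number of terms which must be removed and reinserted to turn $\pi$ into $\sigma$.
\end{dfn}

Write $\lis(f)$ for the length of a longest increasing subsequence of a sequence $f$, with ties broken by position. Then $U(\pi,\sigma)=1-\lis(\sigma^{-1}\pi)/n$. The example above is at distance $1/2$ from the identity.

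Erg\"un, Kannan, Kumar, Rubinfeld, and Viswanathan \cite{EKKRV} showed that sortedness can be tested with $O(\epsilon^{-1}\log n)$ queries, and Fischer \cite{F} showed that the factor $\log n$ is needed for general sequences. The tolerant problem is much harder. The first algorithms \cite{ACCL,PRR} approximate the distance within a factor of about two, which says nothing when $\lis(f)<n/2$. Saks and Seshadhri \cite{SS} then estimated $\lis(f)$ to within $\epsilon n$ in time $(1/\epsilon)^{O(1/\epsilon)}(\log n)^{O(1)}$. This bound is no longer sublinear when $\epsilon=1/\log n$. Later algorithms \cite{ANSS,MS,NV,RSSS} handle shorter subsequences, but their approximation factors grow with $n/\lis(f)$ and their running times are not polylogarithmic in $n$. Newman and Varma \cite{NV} proved that nonadaptive algorithms need $(\log n)^{\Omega(\log(1/\epsilon))}$ queries.

We show that adaptive algorithms can be polynomial in both $1/\epsilon$ and $\log n$.

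\begin{thm}\label{main}
There are an absolute constant $C$ and a randomized algorithm which, given $0<\epsilon\le 1/2$ and query access to a sequence $f$ of length $n\ge2$, returns with probability at least $2/3$ a number between $\lis(f)-\epsilon n$ and $\lis(f)$. Its query complexity and running time are at most $(\epsilon^{-1}\log_2 n)^{C}$, and it uses the terms of $f$ only through comparisons.
\end{thm}

The constant $C$ is very large, and we make no attempt to optimize it. By halving the additive error until it is small compared with the answer, we obtain the following corollary.

\begin{cor}
With probability at least $2/3$, one can approximate within a factor $1+\epsilon$
\begin{enumerate}
\item the length $\lis(f)=\lambda n$, in time $(\log n/(\epsilon\lambda))^{O(1)}$;
\item the distance $U=U(\pi,\sigma)>0$, given query access to $\pi$ and $\sigma^{-1}$, in time $(\log n/(\epsilon U))^{O(1)}$.
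\end{enumerate}
\end{cor}

For the second problem, the bound in \cite{SS} is $(1/(\epsilon U))^{O(1/\epsilon)}(\log n)^{O(1)}$.

\paragraph{Proof outline.}
The algorithm is recursive. To reach accuracy $\theta$, it makes a bounded number of calls at a slightly worse accuracy, and $R^{O(1)}$ calls at accuracy $R\theta$ for a rapidly growing sequence of values $R$. Such a recursion has polynomial cost.

The error of the recursive calls can be charged to those terms which lie near an optimal subsequence (Section \ref{sec:lists}). So we gain a constant factor if we cut the sequence into intervals in which a constant fraction of the terms are far from it. The difficulty is that the right intervals may be at any of many scales, the scale varies from place to place, and we can afford only a bounded number of accurate calls.

We therefore keep a short list of marked intervals, together with a nearly optimal reference solution. We call this structure a \emph{frame} (Section \ref{sec:frames}). A better reference solution lets us discard most marked intervals, because they can be replaced by unions of shorter ones. Fewer marked intervals let us afford more accurate calls, and these give a better reference solution (Section \ref{sec:next}). Each round replaces the size of the frame by a fixed root of it. Once the size is bounded, we finish directly (Section \ref{sec:end}).

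The idea that the error improves when many terms are incompatible with an optimal subsequence is due to Saks and Seshadhri \cite{SS}. Combining many rough estimates with a few accurate ones is the principle behind multilevel Monte Carlo methods \cite{G}, their versions for Bellman equations \cite{BJKK}, and precision sampling \cite{AKO,ANSS}.

\section{Routes and recursive calls}\label{sec:routes}

We allow sequences to have \emph{blank} terms, which belong to no increasing subsequence. We construct a procedure $\Est(\theta)$ which, on a sequence $f$ of length $n$, returns a number in $[\lis(f)-\theta n,\lis(f)]$ with probability at least $2/3$. For $\theta\ge1$ it returns $0$. Let $c>0$ be a small absolute constant, fixed in Section \ref{sec:end}, and put $\theta_1=(1+c/4)\theta$. Let $\ell$ bound the logarithms of the lengths of all sequences passed in the recursion.

\begin{lem}\label{compress}
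Let $h$ be a sequence with $k$ nonblank terms, and let $m\ge1$. With probability $0.99$ we can simulate a sequence $f$ of length at most $(1+c/12)(k+|h|/m)$ with the same nonblank terms in the same order. A query to $f$ takes $(m\ell)^{O(1)}$ queries to $h$. Any $w$ consecutive positions of $f$ come from an interval of $O(mw)$ positions of $h$, which can be found at the same cost.
\end{lem}
\begin{proof}
Give blank terms weight $1/m$ and the others weight $1+1/m$. By sampling, we can estimate the weight of an interval within a factor $1\pm c/(1000\ell)$, with failure probability $2^{-10\ell}$. Take a real interval $(0,W]$, where $W$ is between $1+c/24$ and $1+c/12$ times the total weight. Bisect $h$ repeatedly, and divide $(0,W]$ in proportion to the estimated weights. Each term receives an interval at least as long as its weight. Put each nonblank term at the first integer of its interval, and leave the other integers blank. A query follows one branch of the bisection.
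\end{proof}

Every recursive call receives a sequence $f$ of this form, where one term of $h$ costs one query to the original input. We call $m$ the \emph{compression} of the call. At the top, $f=h$ and $m=1$.

\subsection{Parameters}
Let $\rho_*$ be a sufficiently large absolute constant. The procedure has stages $0,\dots,s$, with $\rho_s=\rho_*$ and $\rho_{r+1}=\rho_r^{1/1000}$. For $r\le s$ put
\[
L_r=\rho_r^{10^{-7}},\qquad R_r=L_r^{1/4000},\qquad \delta_r=L_r^{-20},\qquad \tau_r=\delta_r^{50},
\]
and put $R_{s+1}=1$. Note that $L_{r+1}=R_r^4$. We take the least $s$ for which $R_0\ge\ell/\theta$, so $\rho_0=(\ell/\theta)^{O(1)}$. Except in the analysis of the cost, implied constants do not depend on $\rho_*$.

To avoid boundary effects, let $N$ be the least power of two above $n\rho_0^{10}$. Write $\lfloor N/n\rfloor$ copies of $f$ in succession, each above the previous one, and pad with blanks to length $N$. Repeat this in both directions. All families of intervals below are periodic, and their totals are taken over one period. All intervals that we use will be much shorter than $N$. For an interval $I$, we write $KI$ for the concentric interval of length $K|I|$.

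\subsection{Routes}
We view a nonblank term as a point in the plane, called an \emph{entry}, and identify it with its position. For points $p\le q$ in the coordinatewise order, let $V(p,q)$ be $1/\theta_1$ times the length of a longest increasing subsequence in the box $(x_p,x_q]\times(y_p,y_q]$. The \emph{span} of the pair is $x_q-x_p$. We put $V(p,q)=-\infty$ if $p\not\le q$ or if one of the two is blank. Let $V_{\rm tot}=\lfloor N/n\rfloor\lis(f)/\theta_1$. Our goal is to estimate $V_{\rm tot}$ to within $(1-c/2)N$.

The function $V$ is superadditive. So the \emph{defect}
\[
\df(p_0,\dots,p_k)=V(p_0,p_k)-\sum_i V(p_{i-1},p_i)
\]
of a chain is nonnegative, and it does not increase when points are deleted. If the points do not form a chain, the defect is $\infty$.

\begin{dfn}[Route]
A \emph{route} $\gamma$ is a finite or periodic chain of points in which each step $(p,q)$ has a \emph{credit} between $0$ and $V(p,q)$. For $p\le q$ on the route, $\gamma(p,q)$ is the total credit between them. For a position $z$, let $d_\gamma(z)$ be the least $v\ge1$ for which there are $p\le z\le q$, with $p,q$ on $\gamma$ and of span at most $v$, such that
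\[
V(p,z)+V(z,q)\ge\gamma(p,q)-v.
\]
If there is no such $v$, then $d_\gamma(z)=\infty$.
\end{dfn}

A route is \emph{plain} if all steps have span at most one. Any step can be expanded into a plain route with the same credit, by following a longest increasing subsequence and scaling the credits. We can \emph{reroute} $\gamma$ through $z$ using plain steps. This changes it only within distance $d_\gamma(z)$ of $z$, and loses at most $d_\gamma(z)$ credit.

The \emph{loss} of a periodic route is $V_{\rm tot}$ minus its total credit. Its \emph{loss in an interval} is the largest value of $V(p,q)-\gamma(p,q)$ over its points $p\le q$ in that interval. The losses in disjoint intervals add up to at most the loss of the route.

\subsection{Calls}
Let $X$ be a set of entries in an interval of length $w$. Suppose that membership in $X$ can be decided by comparisons with entries that we have already read. For $R,B\ge1$, we can estimate $\lis(X)/\theta_1$ from below with error at most
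\begin{equation}\label{call}
R\,(|X|+w/B).
\end{equation}
To do this, take the corresponding stretch of copies of $h$ and blank out the terms outside $X$. Apply Lemma \ref{compress} with compression $O(mB)$, and call $\Est$ with accuracy $R\theta_1/(1+c/12)\ge(1+c/8)R\theta$. We refer to this as an \emph{$R$-call}. In particular, an $R$-call estimates $V(p,q)$ from below to within $2R$ times the span.

Our constructions are defined on the whole period but are computed only on demand. Each object uses fresh randomness, and is stored once computed. In the analysis we assume that every call, every sampled average, and every test or selection based on these meets its guarantee. Formally, an outcome which does not is replaced by a fixed outcome which does. In Section \ref{sec:end} we check that the actual run is unlikely to notice this replacement.

\section{Charging the error to nearby entries}\label{sec:lists}

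A \emph{list} is a finite set of items. An item is either an entry, with value $1/\theta_1$, or the box between two entries $a\le b$, with a value at most $V(a,b)$. Given a list and points $p\le q$, let $Z(p,q)$ be the largest total value of items which fit one after another, in increasing order, in the box from $p$ to $q$. Then $Z\le V$, the function $Z$ is superadditive, and it can be computed from the list by dynamic programming.

\begin{lem}\label{lists}
For each $r\le s+1$ and each interval $J$ there is a random list with the following property. For every fixed plain route $\gamma$, with probability at least $1-1/\rho_r$, all points $p\le q$ of $\gamma$ in $J$ satisfy
\[
Z(p,q)\ge\gamma(p,q)-R_r\,\big|\{z\in(x_p,x_q]:d_\gamma(z)\le|J|/\rho_r\}\big|-|J|/\rho_r .
\]
For $r=0$ it takes at most $\rho_0$ queries. For $r>0$ it takes $\rho_{r-1}^{O(1)}$ queries, $R_r$-calls, and lists of stage $r-1$.
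\end{lem}
\begin{proof}
Let $w=|J|$. For $r=0$, list all entries of $J$ if $w<\rho_0$, and nothing otherwise. This works because $R_0\ge1/\theta_1$, and an entry in the box of a plain step has $d_\gamma=1$.

For the inductive step, write $\rho,R$ for the parameters of stage $r-1$, and $\rho',R'$ for those of stage $r$. Start with a list of stage $r-1$ for $J$. If $w<\rho$, this list is enough, since $d_\gamma\ge1$. Otherwise divide $J$ into $B=\lceil100\rho'R\rceil$ nearly equal blocks, of length at most $b=\lceil w/B\rceil$. Sample $B^4$ positions of $J$, and take an independent list of stage $r-1$ for each block. For sampled entries $y\le y'$ in the same block, whose list gives the function $Z_0$, let
\[
X=\{z\text{ in the box from $y$ to $y'$}:\ Z_0(y,z)+Z_0(z,y')\ge Z_0(y,y')-3Rb\}.
\]
Add this box to the list, with the value returned by an $R'$-call on $X$ with parameter $B$.

Fix $\gamma$. Let $P=\{z:d_\gamma(z)\le w/\rho\}$ and $\nu=w/B^3$. Call a block \emph{rich} if it has at least $3\nu$ members of $P$ at distance more than $w/\rho$ from its ends. With failure probability $O(Be^{-B/2})$, in each rich block the sample contains one of the first $\nu$ such members, say $y$, and one of the last $\nu$, say $y'$. The reroutings through these entries are disjoint, and lose at most $2Bw/\rho$ in total.

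Now apply the inductive hypothesis to $O(B)$ routes. In $J$ we use $\gamma$, its rerouting through each chosen entry, and its reroutings through each $y'$ together with the next $y$. In each rich block we use an optimal plain route from $y$ to $y'$. All these applications succeed with probability $1-O(B/\rho)$.

In a rich block, every entry $z$ of the optimal route then satisfies $Z_0(y,z)+Z_0(z,y')\ge V(y,y')-3Rb$, so it lies in $X$. By \eqref{call}, the new item has value at least $V(y,y')-R'(|X|+b/B)$. Conversely, $Z_0(y,y')\ge V(y,y')-2Rb$, so each $z\in X$ has $\df(y,z,y')\le5Rb$. As $y,y'\in P$, this gives $d_\gamma(z)\le6Rb\le w/\rho'$.

To go from $p$ to $q$, use the new items in the rich blocks strictly between the blocks of $p$ and $q$. Use the old list on the at most $B+1$ remaining stretches. These contain at most $2b+O(B\nu)$ members of $P$, and rerouting affects the condition $d\le w/\rho$ only within distance $2w/\rho$ of a chosen entry. So apart from the terms $R'|X|$, the error is at most $3Rb+O(RB\nu)\le w/\rho'$. The sets $X$ that we used are disjoint, which completes the proof.
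\end{proof}

An interval $e=[x,y)$ is \emph{aligned} at stage $r\le s$ if $x$ and $y$ are multiples of a power of two which is at least $\tau_r|e|$. The \emph{full list} of an interval $e$ at stage $r$ is the union of
\begin{itemize}
\item a fresh list from Lemma \ref{lists} for $2e$, and
\item for each $j<r$, the full lists at stage $j$ of all intervals in $3e$ which are aligned at stage $j$ and have length at least $|e|/\rho_r$.
\end{itemize}
For each $j$ there are $\rho_j^{O(1)}$ such intervals. We write $Z_{r,e}$ for the resulting function. A step $(p,q)$ of a route is \emph{recorded at stage $j$} if its credit is $Z_{j,e}(p,q)$ for an aligned $e$ whose ends are within $|e|/100$ of $x_p$ and $x_q$.

\begin{cor}\label{full}
Let $\gamma$ be a route, independent of the fresh list of $e$ at stage $r$, whose steps are plain or recorded at earlier stages. Let $p\le q$ be points of $\gamma$ in $2e$, and let $10/\rho_r\le t\le1$. With probability at least $1-1/\rho_r$,
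\[
Z_{r,e}(p,q)\ge\gamma(p,q)-R_r\,\big|\{z\in(x_p,x_q]:d_\gamma(z)\le t|e|\}\big|-O\big(R_r|e|/(t\rho_r)\big).
\]
\end{cor}
\begin{proof}
There are $O(1/t)$ recorded steps between $p$ and $q$ with span more than $t|e|/3$, and the full list recovers their credits. Expand $\gamma$ into a plain route $\bar\gamma$, and apply Lemma \ref{lists} to the stretches between these steps. Suppose that $d_{\bar\gamma}(z)\le2|e|/\rho_r$, and that $z$ is not within this distance of an end of its stretch. Moving the two witnesses outwards to points of $\gamma$ shows that $d_\gamma(z)\le t|e|$.
\end{proof}

\section{Flat windows and frames}\label{sec:frames}

\subsection{Flat windows}
A \emph{window} is a dyadic interval of positions. Put $\eta=10^{-12}$, $\zeta=\eta/100$, and $\zeta_r=\zeta(1+\sum_{j\le r}1/\rho_j)$. Thus $\zeta_{-1}=\zeta$ and $\zeta_r\le2\zeta$.

\begin{dfn}[Flat window]
A position $z$ is \emph{$(F,\eta')$-typical} in a window $J\ni z$ if at most an $\eta'$ fraction of the pairs $(a,b)\in(21J)^2$ satisfy $a<z<b$ as positions and $\df(a,z,b)>F|J|$. At stage $r$, the window $J$ is \emph{$F$-flat} if all but a $\zeta_r$ fraction of its positions are $(F,\eta)$-typical.
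\end{dfn}

With $R_r$-calls we can estimate these defects to within $42R_r|J|$. So $\rho_r^{O(1)}$ calls suffice for each of the following two operations.
\begin{itemize}
\item \emph{Test} $J$. If it passes, it is $100R_r$-flat. If it fails, more than a $\zeta_{r-1}$ fraction of its positions are not $(1,\eta/2)$-typical.
\item \emph{Select} an entry in the middle third of $J$, which is $(F+100R_r,2\eta)$-typical whenever $J$ is $F$-flat. For this, we sample entries and keep the one with the smallest estimated quantile of the defects.
\end{itemize}
A window is \emph{rough} if it has failed a test or has length at most $2^{10}$. It is \emph{lossy} for $\gamma$ if $\gamma$ has loss more than $|J|/2$ in $23J$. By the Vitali covering lemma, the lossy windows cover at most a constant times the loss of $\gamma$.

\begin{lem}\label{rough}
If $J$ becomes rough at stage $r$ and is not lossy for $\gamma$, then in one of the $21$ windows of length $|J|$ in $21J$, more than a $\zeta_{r-1}$ fraction of the positions have $d_\gamma>\zeta|J|/10$.
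\end{lem}
\begin{proof}
For short windows this holds because $d_\gamma\ge1$. Otherwise, consider $a<z<b$ in $21J$, more than $\zeta|J|$ apart, each with $d_\gamma\le\zeta|J|/10$. Rerouting through all three gives $\df(a,z,b)\le|J|/2+\zeta|J|\le|J|$. If the conclusion were false, every such $z\in J$ would be $(1,\eta/2)$-typical, and $J$ would have passed.
\end{proof}

\begin{lem}\label{three}
Let $z_1<z_2<z_3$, and let numbers $F_v$ be given for the powers of two $v\le3(z_3-z_1)$. Suppose that $z_i$ is $(F_{|Q_i|},2\eta)$-typical in a window $Q_i$ of length more than $2^{10}$, and is at distance at least $|Q_i|/3$ from the other two. Suppose also that, for each $v\ge|Q_i|$, the windows of length $v$ within distance $3v$ of $z_i$ are $F_v$-flat. Then $\df(z_1,z_2,z_3)=O(\sum_vF_vv)$.
\end{lem}
\begin{proof}
We go through the scales $v$ in increasing order, and $z_i$ becomes active at scale $|Q_i|$. At scale $v$, the active points form clusters of diameter at most $v$ which are at least $v/3$ apart. A \emph{flank} of a cluster $C$ is a pair $(a,b)$ of positions on its two sides, each at distance in $(v/100,v/50]$ from it. We maintain that at least half of the flanks are \emph{good}, meaning that $\df(a,C,b)\le D(C)$, where $\sum_CD(C)=O(\sum_{u\le v}F_uu)$. For a newly active point this follows from typicality.

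To pass to scale $2v$, merge clusters which are within distance $v$. For each resulting cluster $C$, choose independently a random flank of each constituent, and a random flank $(a',b')$ of $C$ at scale $2v$. Insert the at most six inner points between $a'$ and $b'$, one at a time. Each inserted point is uniform in an interval of length about $v/100$ covered by flat windows. Its two neighbours are independent of it, and are uniform in intervals of at least about that length. So each insertion has defect at most $F_vv$, except with probability $10^{-4}$.

The inner flanks are all good with probability at least $1/8$. Conditioned on this, all insertions are still cheap with probability more than $1/2$. Insert the constituents and delete the inner points. We find that $\df(a',C,b')$ is at most $6F_vv$ plus the sum of the previous bounds, for at least half of the pairs $(a',b')$. At the end there is one cluster $C$, and $\df(C)\le\df(a,C,b)$.
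\end{proof}

\subsection{Frames}
Two intervals are \emph{$K$-related} if their convex hull is at most $K$ times as long as each of them. We fix a stage $r$ and drop the subscripts from $\rho,L,R,\delta,\tau$. A frame consists of the following data.

\begin{itemize}
\item A family of \emph{terminal} windows. Each is either rough or designated as \emph{stopped}. A window $Q$ is \emph{low} if some terminal window $T$ satisfies
\begin{equation}\label{low}
\dist(Q,T)+30|Q|\le100|T|.
\end{equation}
Terminal windows and subwindows of low windows are low.
\item A partition into windows of length more than $2^{10}$, called \emph{cells}. A window is \emph{whole} if it is a union of cells.
\item A route $S$ whose points, called \emph{vertices}, are entries, one in the middle third of each cell. Let $S(x)$ be the vertex of the cell containing $x$. For $I=[x,y)$, write $V[I]=V[x,y]=V(S(x),S(y))$, and let $g[I]=g[x,y]$ be the credit of $S$ between these vertices.
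\item A family of aligned intervals, called \emph{marks}. For each mark $e=[x,y)$, the cells containing $x$ and $y$ have length at most $\delta^2|e|$.
\end{itemize}

We say that a route \emph{follows} $S$ on an interval if it agrees there with a plain expansion of $S$. Let $a(z)$ be the greatest length of a window containing $z$ which satisfies \eqref{low} for a stopped $T$. Let $\spn_\gamma(z)$ be the span of the step of $\gamma$ which has $z$ strictly between its ends. Each of these is $0$ if there is no such window or step.

\begin{dfn}[Frame]
These data form a \emph{frame} if the following conditions hold. In (F2) and (F3), $J$ is any whole window which is $\rho$-related to a mark.
\begin{enumerate}
\item[(F1)] Every cell is low. Every low window which is $\rho$-related to a mark lies in a cell.
\item[(F2)] Put $F_v=100R(|J|/v)^{1/2}$. If $Q\subseteq J$ is a cell and $|Q|\le v\le|J|$, the windows of length $v$ within distance $4v$ of $Q$ are $F_v$-flat. The vertex of $Q$ is $(2F_{|Q|},2\eta)$-typical in $Q$.
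\item[(F3)] For $x\le y$ in $21J$ we have $V[x,y]\le g[x,y]+L|J|$. If $J$ is a cell, then $V[J]\le g[J]+10R|J|$.
\item[(F4)] For each position $z$, at most $\rho^2$ marks $e$ satisfy $\dist(z,e)\le\rho|e|$.
\item[(F5)] There are a family $\Gamma$ of disjoint marks and a route $\gamma$ of loss at most $\delta N$ which follows $S$ outside $\Gamma$. Its steps are plain or recorded at stages up to $r$. All but $\delta N$ positions $z$ lie in some $e\in\Gamma$ and satisfy
\begin{equation}\label{star}
\max\{d_\gamma(z),d_S(z)\}>\tau|e|\qquad\text{and}\qquad a(z)\le\max\{10\spn_\gamma(z),\,|e|/\rho^{1/5}\}.
\end{equation}
\end{enumerate}
\end{dfn}

The algorithm never learns $\Gamma$ or $\gamma$. The first inequality in \eqref{star} says that $\gamma$ stays away from $S$ inside the marks that it uses. The second will ensure that stopped windows do no harm at the end. Given $\Gamma$, let $\Omega$ be the set of positions which lie in no member of $\Gamma$, or within $2\delta|e|$ of an end of some $e\in\Gamma$. Then $|\Omega|=O(\delta N)$.

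Call a whole window \emph{central} if it is $\rho^{3/4}$-related to a mark.

\begin{lem}\label{basic}
Let $J$ be a central window of a frame.
\begin{enumerate}
\item[(a)] The cells meeting $21J$ have length at most $2|J|$.
\item[(b)] Let $z_1<z_2<z_3$ lie within distance $O(|J|)$ of $J$. Suppose that each $z_i$ is $(O(R)(|J|/|Q_i|)^{1/2},2\eta)$-typical in a whole window $Q_i$, and is at distance at least $|Q_i|/3$ from the others. Then $\df(z_1,z_2,z_3)=O(R|J|)$. In particular, this holds for any three vertices there.
\item[(c)] In each cell contained in $J$, all but a $\zeta_r$ fraction of the positions have $d_S=O(R|J|)$.
\end{enumerate}
Moreover, every position $z$ satisfies
\begin{equation}\label{near}
d_\gamma(z)=O(L)\,(d_S(z)+\mu),
\end{equation}
where $\mu$ is the greatest length of a member $[x,y)$ of $\Gamma$ for which the interval from $S(x)$ to $S(y)$ comes within distance $d_S(z)$ of $z$, or $0$ if there is none.
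\end{lem}
\begin{proof}
If a cell of length at least $4|J|$ met $21J$, then \eqref{low} would make the parent of $J$ low. This contradicts (F1), and proves (a). For (b), apply Lemma \ref{three} and (F2) to windows of length $O(|J|)$, and note that $\sum_v(|J|v)^{1/2}=O(|J|)$. For (c), apply (b) to a typical position $z$ and the vertices $S(z\pm5|J|)$, and use $V\ge g$.

For \eqref{near}, move the witnesses for $d_S(z)$ outwards along $S$ to the nearest vertices outside $\Gamma$. These lie on $\gamma$. Between them, (F3) shows that the credit of $\gamma$ exceeds that of $S$ by $O(L|e|)$ on each $e\in\Gamma$, and the two agree elsewhere.
\end{proof}

An \emph{inquiry} to a frame asks for one of the following: the cell and vertex of a position; the marks in (F4) for a position; a value $g[x,y]$ as in (F3), to within $|J|/\rho$; or the total credit of $S$, to within $N/\rho$.

\begin{prop}\label{frames}
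Suppose that at most $\zeta n/2$ terms of $f$ are blank. With probability at least $0.99$, we can define a frame at each stage $0,\dots,s$. An inquiry at stage $0$ takes $\rho_0^{O(1)}$ queries. An inquiry at stage $r+1$ takes $\rho_r^{O(1)}$ queries, inquiries at stage $r$, $R_{r+1}$-calls, and full lists of stage $r+1$.
\end{prop}

\section{From one frame to the next}\label{sec:next}

In this section we prove Proposition \ref{frames}. Suppose that we have a frame at stage $r$, with $\Gamma$ and $\gamma$ as in (F5). Primes refer to stage $r+1$. We put
\[
\xi=(\delta')^6=L^{-0.12}.
\]
The first frame is constructed at the end of the section.

\subsection{The stopped windows}
A \emph{node} is a cell, or a whole window which is $\rho^{1/2}$-related to a mark. The nodes form a forest under inclusion. By (F4), its depth is $O(\rho^2\log\rho)$. For a whole window $J$, put $W(J)=g[J]$ if $J$ is a cell, and $W(J)=V[J]$ otherwise.

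The \emph{drop} at a node $J$ with children $J_i$ is $(W(J)-\sum W(J_i))/|J|\ge0$. A \emph{random descent} moves to a child with probability proportional to its length. The expected total drop from $J$ to any partition of $J$ into nodes $J_i$ is given by the same formula.

We would like to stop the descent while the drop is still small, but later than the scale at which $\gamma$ leaves $S$. For the analysis, call a node $J$ \emph{final} if it is a cell, is lossy for $\gamma$, or meets some $e\in\Gamma$ with $|e|\ge\rho^{1/4}|J|$.

\begin{lem}\label{drop}
If no node containing $J$ is final, then the expected drop from the node $J$ to the first final node is at most $D=O(R\log\rho)$.
\end{lem}
\begin{proof}
We start from $V[J]$ and cut at vertices, bounding the cost by Lemma \ref{basic}(b). First cut off the at most two members of $\Gamma$ which cross the ends of $J$. This costs $O(R|J|)$. The remaining middle part, if any, has its ends on $\gamma$, and $J$ is not lossy. So at a further cost of $|J|$ we may replace $V[J]$ by the sum of $V[e\cap J]$ over $e\in\Gamma$, plus the credit of $S$ elsewhere.

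Next cut each $e\cap J$ at the ends of the windows of length about $\min\{|e|,|J|\}$. Keep bisecting those windows which meet $e$, are not cells, and are longer than $|e|/\rho^{1/4}$. They are central, so this costs $O(R\log\rho)\min\{|e|,|J|\}$.

We have now cut at all ends of the first final nodes. By superadditivity, the pieces inside each such node $J'$ have total value at most $W(J')$, unless $J'$ is a cell whose step belongs to some $e\in\Gamma$. Such a cell has length at least $|e|/(2\rho^{1/4})$, so the discrepancy is $O(R|J'|)$ by (F3).
\end{proof}

\begin{lem}\label{stop}
We can designate disjoint nodes, none of them cells, as stopped, so that the following hold.
\begin{enumerate}
\item[(a)] From a node not properly contained in a stopped node, the expected drop to a stopped node or a cell is $O(R^3\log^2\rho)$.
\item[(b)] The stopped nodes which lie in no final node have total length at most $\delta N$.
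\end{enumerate}
Deciding whether a node is stopped takes $\rho^{O(1)}$ inquiries and $R'$-calls.
\end{lem}
\begin{proof}
Let $b=\lceil R\rceil$, and choose $k=O(1)$ so that $b^k$ exceeds the depth of the forest. We define $j$-special nodes for $j=0,\dots,k-1$ in turn. Let $J$ be a node, not a cell, whose depth is a multiple of $b^j$. Its \emph{$j$-run} is a random descent of $b^j$ steps, which ends early at a cell or at a node that is $i$-special for some $i<j$. That node may be $J$ itself. We estimate the expected drop of the run to within $D$, and call $J$ \emph{$j$-special} if the estimate exceeds $3D$.

The estimate can be made by sampling. Indeed, $g$ is additive, and $(W(J')-g[J'])/|J'|$ lies in $[0,L]$ and vanishes on cells. The definitions are nested to depth $k$, so the cost is $\rho^{O(1)}$.

From any node, the expected drop to the first special node or cell is at most $4kbD$. To see this, divide the remaining steps into at most $kb$ blocks, where a block of length $b^i$ starts at a depth divisible by $b^i$. If we get past the start of such a block, then the node there is not $i$-special. Within the block we go no further than its $i$-run, so the block contributes at most $4D$. The same argument bounds the expected drop from any node inside a $j$-run to the end of that run.

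On each path from a root, stop at the first node which is $0$-special or is the $H$-th special node, where $H$ is a large multiple of $b\log\rho$. The drop at a node which is not $0$-special is at most $4D$. So the expected drop in (a) is $O(HkbD)$, as claimed.

For (b), let $J$ be $j$-special and in no final node. Its run has expected drop at least $2D$, and by Lemma \ref{drop} at most $D$ of this comes before the first final node. So with probability at least $1/(4kb)$, the run meets a final node strictly before its end. This is impossible for $j=0$. For fixed $j$, the runs along a path do not overlap. Hence a descent meets $H$ special nodes before a final one with probability at most $k(1-1/(4kb))^{H/k-1}\le\delta$.
\end{proof}

\subsection{The new cells and the new reference route}
Test, at stage $r+1$, every window which is $\rho^{1/2}$-related to a mark. Add those which fail, and the stopped nodes, to the terminal windows. The \emph{new cells} are the maximal members among the old cells and the low windows which are $\rho^{2/3}$-related to a mark. Call a new cell \emph{changed} if it is $\rho^{2/3}$-related to a mark. Select a new vertex in each changed cell, and keep the old vertex in every other cell.

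A changed cell $Q$ is $100R$-flat by (F2), so its new vertex is $(200R,2\eta)$-typical. Thus Lemma \ref{basic}(b) applies to it. In particular, the new vertices form a chain $S'$, and the vertex of $Q$ has $d_S=O(R|Q|)$. A step with an end in a changed cell gets its credit from an $R'$-call. The other steps keep their credits.

To compare the two routes, let $Q$ be the new cell containing $x$, and let $\bar x$ be its left end. If $Q$ is unchanged, put $o(x)=0$. Otherwise let $p=S(\bar x-10|Q|)$, and let $o(x)$ be an estimate, made once for $Q$ by $R'$-calls, of $V(p,S'(x))-V(p,S(\bar x))$. Let $a\le p$ be an old vertex, and let $b$ be an old vertex to the right of $Q$. If everything lies within distance $O(|J|)$ of a central window $J$, then Lemma \ref{basic}(b) gives
\begin{equation}\label{offset}
\begin{aligned}
V(a,S'(x))&=V(a,S(\bar x))+o(x)+O(R|J|),\\
V(S'(x),b)&=V(S(\bar x),b)-o(x)+O(R|J|),\\
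V'[x,y]&=V[\bar x,\bar y]+o(y)-o(x)+O(R|J|).
\end{aligned}
\end{equation}
The first line comes from cutting at $p$. The other two follow by measuring from a common vertex far to the left. Applying the last line at the scale of the larger of two adjacent cells, we see that each new cell $Q=[x,y)$, with successor $Q^+$, satisfies
\begin{equation}\label{link}
g'[Q]\ge W(Q)+o(y)-o(x)-O(R)(|Q|+|Q^+|).
\end{equation}
If neither cell is changed, then simply $g'[Q]=W(Q)=g[Q]$.

\begin{lem}\label{newframe}
Conditions (F1)--(F3) hold at stage $r+1$ for all windows which are $\rho^{1/3}$-related to an old mark. The corresponding inquiries can be answered at the cost stated in Proposition \ref{frames}.
\end{lem}
\begin{proof}
Condition (F1) holds by construction, and hence so does Lemma \ref{basic}(a).

For (F2), first let $v\ge|J|/R^3$. A window of length $v$ within distance $4v$ of the new cell $Q$ was tested. If it had failed, the window of length $2v$ containing $Q$ would be low, and $Q$ would not be a cell. So it is $100R'$-flat. For smaller $v$, apply the old (F2) to the window of length about $2|J|/R^3$ containing $Q$. The bound for the vertex follows in the same two cases, since it is $(200R',2\eta)$-typical in the first.

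For (F3), cover $21J$ by $O(1)$ windows $J_i$ of length $2|J|$. These are unions of new cells. Since $V'-g'$ is nonnegative and superadditive, it suffices to treat their union $[x,y)$. By \eqref{offset}, Lemma \ref{basic}(b) and the old (F3),
\[
V'[x,y]\le\sum_iW(J_i)+o(y)-o(x)+O(R|J|).
\]
Each stopped node lies in a new cell. So Lemma \ref{stop}(a) bounds $\sum W(J_i)$ by the sum of $W(Q)$ over the new cells in $[x,y)$, plus $O(R^3\log^2\rho)|J|$. Now \eqref{link} gives $V'[x,y]\le g'[x,y]+R^4|J|$, and $R^4=L'$. The statement about cells holds by the choice of the credits.

Cells and vertices can be found from the marks listed in (F4). Finally,
\[
g'[x,y]=g[\bar x,\bar y]+o(y)-o(x)+\sum_{Q=[u,u')}\big(g'[Q]-g[Q]-o(u')+o(u)\big),
\]
where the sum is over the new cells in $[\bar x,\bar y)$. A term vanishes unless $Q$ or $Q^+$ is changed. Otherwise, by \eqref{offset} and (F3), it is $O(L)$ times the length of the larger changed cell, to which we assign it. So the sum can be estimated by sampling positions. The total credit is estimated in the same way.
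\end{proof}

\subsection{Cutting the route at new vertices}
This subsection and the next are used only in the analysis. For a position $x$, let $w(x)$ be the largest of the following three numbers:
\begin{itemize}
\item $d_\gamma(S'(x))$;
\item the length of the new cell containing $x$;
\item $w_0(x)=\max\{\tau|e|/L^2: e\in\Gamma,\ \dist(x,e)\le\delta|e|\}$, which is $0$ if there is no such $e$.
\end{itemize}
Go through the positions in increasing order of $w$. Choose $x$ unless a chosen position lies at distance less than $w(x)/\xi$ from it. The chosen positions divide the period into intervals, which we call \emph{parts}. Each part $I$ satisfies
\begin{equation}\label{greedy}
w(x)\le\xi|I|\ \text{ at its ends},\qquad w(x)\ge\xi\dist(x,\partial I)\ \text{ for }x\in I.
\end{equation}
Reroute $\gamma$ through $S'(x)$ for all chosen $x$. The reroutings are disjoint and lose at most $\xi N$.

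Call a part \emph{regular} if it is $\rho^{1/20}$-related to a member of $\Gamma$. If an end of $I$ is within $\delta|e|$ of some $e\in\Gamma$, then $|e|\le L^2|I|/\tau$ by \eqref{greedy}. It follows that
\begin{equation}\label{regular}
I\text{ is regular if some }e\in\Gamma\text{ has }|e|\ge|I|/L^{10}\text{ and }\dist(e,I)\le|I|/\delta^2+\delta^2|e|.
\end{equation}

Let $\cB$ be the union of the following sets:
\begin{itemize}
\item $\Omega$ and the lossy windows;
\item the stopped nodes in Lemma \ref{stop}(b);
\item for each maximal terminal window $T$ with $|T|\ge1/\delta$, the positions whose distance from $T$ is within $\delta|T|$ of $100|T|$.
\end{itemize}
Then $|\cB|=O(\delta N)$. A newly stopped node $T\not\subseteq\cB$ lies in a final node which is neither a cell nor lossy. Since $T\not\subseteq\Omega$, we conclude that
\begin{equation}\label{late}
T\text{ meets some }e\in\Gamma\text{ with }|e|\ge\rho^{1/4}|T|.
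\end{equation}

\begin{lem}\label{irregular}
The irregular parts have total length $O(N/L^8)$, and the sum of $V'[I]-g'[I]$ over them is $O(N/L^7)$.
\end{lem}
\begin{proof}
For the first claim, by the Hardy--Littlewood maximal inequality it suffices to show that $I$ is regular if $\cB$ has density less than $L^{-12}$ in every interval containing $I$. Let $x$ be the midpoint of $I$, and let $Q\subseteq I$ be its new cell. Then $w(x)\ge\xi|I|/3$.

If $w(x)=w_0(x)$, the responsible $e$ is longer than $I$. So an end of $I$ is also within $\delta|e|$ of $e$, and $I$ is regular. Otherwise, \eqref{near} and $d_S(S'(x))=O(R|Q|)$ show that either \eqref{regular} applies or $|Q|\ge|I|/L^2$. Assume the latter. If $Q$ is an old cell, then it is not contained in $\cB$, so it meets some $e\in\Gamma$. Then $|e|\ge|Q|$, and \eqref{regular} applies.

If $Q$ is not an old cell, then by (F1) it is low because of a new terminal window $T$, which we take to be maximal. We have $|T|\ge|Q|/4$ and $T\not\subseteq\cB$. Also $|T|\le1000|I|/\delta$. Indeed, otherwise $I\not\subseteq\cB$ would imply that a window of length about $\delta|T|/100$ containing $x$ is low, and it would be larger than $Q$.

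We claim that some $e\in\Gamma$ with $|e|\ge|T|/L^6$ lies within distance $O(|T|)$ of $T$, so that \eqref{regular} applies. If $T$ is stopped, this is \eqref{late}. Suppose that $T$ is rough, and that all old cells and members of $\Gamma$ within distance $30|T|$ are shorter than $|T|/L^6$. By Lemma \ref{basic}(c) and \eqref{near}, all but a $\zeta_r$ fraction of each cell in $21T$ then have $d_\gamma=O(R|T|/L^5)$. This contradicts Lemma \ref{rough}, as $T$ is not lossy. So there is a long cell or a long member of $\Gamma$ near $T$. By the density assumption, a long cell meets a member of $\Gamma$ near $T$, which is at least as long. This proves the claim.

For the second statement, let $I=[x,y)$ be irregular. Take old vertices just beyond its end cells, as in \eqref{offset}, and move them outwards to the nearest vertices $a,b$ outside $\Gamma$. At an unchanged end cell, start from its own vertex. By \eqref{regular}, the span of $(a,b)$ is $O(|I|)$. By (F3), $\gamma(a,b)$ exceeds the credit of $S$ by $O(L|I|)$. We have
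\[
V'[I]\le V(a,b)-V(a,S'(x))-V(S'(y),b).
\]
Bound the last two terms by \eqref{offset} at the scale of the end cells, and sum \eqref{link} over $I$. This gives
\[
V'[I]-g'[I]\le O(L|I|)+V(a,b)-\gamma(a,b).
\]
The extension from $I$ to $a$ or $b$ contains no other irregular part, because such a part would meet a long member of $\Gamma$ and be regular by \eqref{regular}. So the intervals from $a$ to $b$ have bounded overlap, and the losses in them add up to $O(\delta N)$.
\end{proof}

\subsection{Grouping the parts}
A \emph{candidate} is an interval $E$ which is aligned at stage $r+1$, is $\rho^{1/10}$-related to an old mark, and has new end cells of length at most $(\delta')^2|E|$. All new marks will be candidates, so Lemma \ref{newframe} covers what the new frame requires.

We combine the parts into candidates as follows. Take the longest unassigned part, of length $\sigma$ say, and call an unassigned part \emph{long} if its length is at least $\xi\sigma$. Let $u$ be the largest power of two which is at most $\max\{1,\xi^2\sigma\}$. From each end of the part, move outwards to the first multiple of $u$ which is not interior to a long part, or is at distance at least $\sigma/\xi$. Let $E$ be the resulting interval. Assign to $E$ all unassigned parts which meet its interior, and repeat.

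The intervals $E$ are disjoint, since the ends of the earlier ones are multiples of $u$ and are not interior to unassigned parts. They are aligned, since $|E|\le3\sigma/\xi$. Between consecutive long parts in $E$ there is a gap of length at most $u$. So all but $O(\xi|E|)$ of the length of $E$, and of the parts assigned to it, lies in long parts contained in $E$. Call such a long part \emph{good} if it is regular, and call $E$ a \emph{group} if it contains a good part.

Each end of a group $E$ is within $O(\xi|E|)$ of an end of a long part, where the cell has length at most $\xi|E|$. By Lemma \ref{basic}(a) for the new cells, $E$ is a candidate.

Let $\gamma_1$ agree with the rerouted $\gamma$ on the good parts, and follow $S'$ on the others. By Lemma \ref{irregular} and the new (F3), its loss is $O(L'\xi N)$.

\begin{lem}\label{groups}
All but $O(\xi N)$ positions $z$ lie in a good part $I$ of a group $E$, at distance at least $3\xi|I|$ from its ends, and satisfy \eqref{star} at stage $r+1$ for $\gamma_1$, $S'$ and $E$.
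\end{lem}
\begin{proof}
Only $O(\xi N)$ positions fail the requirement on their location. We also discard $\Omega$, the exceptions to the old \eqref{star}, and the intervals $201T$ for newly stopped $T\subseteq\cB$. Let $z$ be a remaining position, and let $e\in\Gamma$ contain it.

By \eqref{greedy}, we have $|e|\le L^2|I|/\tau$, and the step of $\gamma$ over $z$ is unchanged. If a newly stopped $T$ is within $100|T|$ of $z$, then \eqref{late} and $z\notin\Omega$ give $|T|\le|e|/\rho^{1/4}$. So the old bound on $a(z)$ implies the new one.

For the other inequality, put $v=\tau'|E|$, and call a remaining position \emph{shared} if both $d_{\gamma_1}$ and $d_{S'}$ are at most $v$ there. Then also $d_\gamma\le v$. Divide $I$ into blocks of length about $v/\xi$. We show that the shared positions in a block are within $3v$ of each other, which proves the lemma.

Suppose that $y<y'$ are shared and further apart. Let $p\le y\le q$ and $p'\le y'\le q'$ be their witnesses on $\gamma$, and let $a\le y\le b$ and $a'\le y'\le b'$ be their witnesses on $S'$. There are two distinct new vertices here, so the new cells nearby have length $O(v/\xi)$. Consider the two chains
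\[
p,y,b,a',y',q'\qquad\text{and}\qquad a,y,q,p',y',b'.
\]
Their values add up to at least $\gamma(p,q')+S'(a,b')-4v$. By the new (F3), the second has value at most $S'(a,b')+O(L'v/\xi)$. So the first shows that $d_\gamma(b)=O(L'v/\xi)$.

Since $|E|\le3|I|/\xi^2$ and $\tau'\le\xi^8$, this is much less than $\xi^2|I|$. But $w(b)\ge\xi^2|I|$ by \eqref{greedy}. Hence $w_0(b)\ge v/\xi$. As $y\notin\Omega$, the responsible $e\in\Gamma$ contains $y$, and $v/\xi\le\tau|e|/L^2$. Finally, \eqref{offset} and \eqref{link} turn $d_{S'}(y)\le v$ into $d_S(y)=O(Rv/\xi)\le\tau|e|$. So $y$ violates the old \eqref{star}, a contradiction.
\end{proof}

Put $\kappa=(\delta')^3$. Discard each group in which more than a $\kappa$ fraction of the positions are exceptions to Lemma \ref{groups}. Also discard each group $E$ whose credit is less than $g'[E]-|E|$. Let the route follow $S'$ on these groups. They have total length $O(\kappa N)$, so the loss is now $O(L'\kappa N)$. For the positions in Lemma \ref{groups}, condition \eqref{star} is not affected by changes to the route outside their own part.

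\subsection{The new marks}
We first mark the candidates on which the lists may be inaccurate. By the new (F3), we can compare $d_{S'}(z)$ with a threshold $u$, up to a factor $O(L')$. To do so, we look at the cell of $z$ and estimate $\df(a,z,b)$ for new vertices $a,b$ at distance $\Theta(u)$. By sampling, we can therefore mark candidates $E$ so that the following hold.
\begin{itemize}
\item If $E$ is not marked, at most $2\kappa|E|$ of its positions satisfy $\tau'|E|<d_{S'}(z)\le3|E|$.
\item If $E$ is marked, at least $\kappa|E|$ of its positions satisfy these inequalities up to factors $O(L')$.
\end{itemize}
A position satisfies the weaker inequalities for $O((\tau')^{-2}\log L')$ candidates containing it. So these marks have total length at most $(L')^{3000}N$.

For a candidate $E=[x,y)$, write $Z(E)=Z_{r+1,E}(S'(x),S'(y))$. Let $E$ be a remaining group which is not marked. A nonexceptional position of $E$ with $d_{\gamma_1}\le\tau'|E|$ has $d_{S'}>\tau'|E|$ by \eqref{star}. It also has $d_{S'}\le3|E|$, because the credit of $E$ is at least $g'[E]-|E|$. So there are only $O(\kappa|E|)$ positions with $d_{\gamma_1}\le\tau'|E|$ between the two end vertices. The route does not depend on the fresh lists of stage $r+1$. Hence Corollary \ref{full} gives, with probability at least $1-1/\rho'$,
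\begin{equation}\label{accurate}
Z(E)\ge\gamma_1(S'(x),S'(y))-O(R'\kappa|E|).
\end{equation}
If this fails, we let the route follow $S'$ on $E$.

We now mark a few more candidates, so that the other unmarked groups can be replaced. The \emph{level} of a candidate $E$ is a multiple of $\kappa$ which estimates $(Z(E)-g'[E])/|E|$ to within $\kappa$. The groups satisfying \eqref{accurate} have levels between $-2$ and $O(L')$.

We use two dyadic grids, the usual one and its translate by $N/3$. By the standard one-third trick, every interval lies in a dyadic interval of one of them which is at most six times as long. Fix a grid and one of the $O(L'/\kappa)$ levels. Call a dyadic interval $J$ \emph{useful} if it contains a candidate of at least this level and of length at least $|J|/6$. Let $M=\lceil1/\kappa\rceil$. A point is \emph{poor in $J$} if it lies in fewer than $M$ useful intervals properly inside $J$. \emph{Keep} a useful interval if one of $M^3$ independent random points of it is poor in it. In each kept $J$, mark all candidates of length at least $|J|/6$.

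A point is poor in at most $M$ useful intervals. So the kept intervals have expected total length at most $M^4N$. Summing over levels and grids, all marks together have expected total length $O((L')^{3000}N)$.

\begin{lem}\label{replace}
Let $E$ be a candidate with one of these levels. If $E$ is not marked, we can choose disjoint marks inside $E$, of at least the same level, so that the expected length left uncovered is $O(\kappa|E|)$. Here the uncovered length is counted as zero if $E$ is marked.
\end{lem}
\begin{proof}
Use the level of $E$, and a grid with a useful $J_0\supseteq E$ such that $|J_0|\le6|E|$. Let $\phi(J)$ be the fraction of the points of $J$ which are poor in it. If $\phi(J_0)>\kappa$, then $E$ is marked except with probability less than $\kappa$. So suppose that $\phi(J_0)\le\kappa$.

Follow the useful intervals properly inside $J_0$ which contain a random point, from large to small, until $M$ of them have been kept. On reaching $J$, the probability that $J$ is kept is $1-(1-\phi(J))^{M^3}$. The probability that the point is poor in $J$ and $J$ is not kept is $\phi(J)(1-\phi(J))^{M^3}$, which is smaller by a factor of at least $M^3$. So the expected number of events of the second kind is at most $M/M^3$. If the point lies in $M$ useful intervals but in fewer than $M$ kept ones, such an event occurs. Hence, in expectation, all but $O(\kappa|E|)$ of $E$ lies in at least $M$ kept intervals inside $J_0$.

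Number the kept intervals inside $J_0$ by generation. Put $k=\lceil6\ln(1/\kappa)\rceil$ and $j=\lfloor M/k\rfloor$. In round $i=1,\dots,k$, consider the kept intervals of generation $ij$ which lie in $E$ and avoid the marks chosen so far. Choose in each a mark of the required level which covers a sixth of it. An interval of this generation which meets the part of $E$ still in play can be unusable only if it contains an end of $E$ or of a mark from the previous round. Such intervals have total length $O(2^{-j}|E|)$, and we abandon them. So after $k$ rounds, the additional uncovered length is $O((5/6)^k+k2^{-j})|E|=O(\kappa|E|)$.
\end{proof}

On each unmarked group satisfying \eqref{accurate}, replace the route by one recorded step of credit $Z(e)$ on each mark $e$ from Lemma \ref{replace}, and follow $S'$ in between. By the definition of levels, the expected loss is $O(L'\kappa|E|)$.

Every position of such a mark $e$ which is strictly between the ends of its step satisfies \eqref{star}. Indeed, its distance from the route is at least the span of the step. Also, no low window of length at least $2|e|$ meets $e$, by the new (F1) and the bound on the end cells.

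Finally, to ensure (F4), delete each mark $e$ for which more than $(\rho')^2$ marks $\tilde e$ have $|\tilde e|\ge|e|$ and $\dist(e,\tilde e)\le3\rho'|\tilde e|$. By Markov's inequality, the deleted marks cover at most $N/\sqrt{\rho'}$ positions in expectation. Let the route follow $S'$ on those that it used.

Let $\gamma'$ be the resulting route, and let $\Gamma'$ consist of the surviving marked groups and replacement marks. The loss of $\gamma'$ and the number of exceptions in (F5) both have expectation $O((\delta')^2N)$. So (F5) holds with probability $1-O(\delta')$. All decisions about marks near a position involve only candidates near sampled positions, which can be listed using the old (F4). They take $\rho^{O(1)}$ operations. This completes the passage to stage $r+1$.

\subsection{The first frame}
At stage $0$ no recursive calls are needed, as $R_0\theta\ge1$. Test all windows, let the rough ones be terminal, and let the cells be the maximal low windows. Entries in three different copies of $f$ have defect at most $n/\theta_1$. Since there are few blanks, all windows of length at least $nR_0^2$ pass. So the cells have length $O(nR_0^2)$.

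Select a vertex in each cell. Conditions (F1) and (F2) hold for all windows, by the argument of Lemma \ref{newframe}. The vertices form a chain by Lemma \ref{three}. Give every step credit $0$. Then (F3) holds, since $V$ is at most $R_0$ times the span. Mark all aligned intervals of length at most $n\rho_0$ with short enough end cells. Then (F4) holds.

For (F5), start from a plain route of loss zero, and cut and group it as above with $w_0=0$ and $\xi=\delta_0^6$. Here $w=O(nR_0^2)$, so all groups are marks, and we regard all parts as regular. In the proof of Lemma \ref{groups}, the conclusion $w_0(b)\ge v/\xi$ is now already a contradiction. There are no stopped windows. So (F5) holds.

The longest mark or cell grows by a factor of at most $\rho_r$ from stage $r$ to the next, so all intervals are indeed much shorter than $N$. The failure probabilities add up to $O(\delta_s)$. This proves Proposition \ref{frames}. \qed

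\section{Proof of the main theorem}\label{sec:end}

In the next two lemmas we work with the frame at stage $s$, whose parameters are constants.

\begin{lem}\label{gain}
There is an absolute constant $c_0>0$, independent of $\rho_*$ and $c$, such that at least $c_0N$ positions $z\notin\Omega$ satisfy $d_\gamma(z)>\tau^3|e|$, where $e\in\Gamma$ contains $z$.
\end{lem}
\begin{proof}
Discard $\Omega$, the exceptions to \eqref{star}, and the intervals $201T$ for lossy windows $T$. This removes $O(\delta N)$ positions. Let $x\in e$ be a remaining position, with cell $Q$. One of the following three cases holds for at least $N/4$ such positions.

\emph{Case 1: $|Q|\le\tau^2|e|$.} By Lemma \ref{basic}(c), most positions of $Q$ have $d_S\le\tau|e|$. Those which satisfy \eqref{star} have $d_\gamma>\tau|e|$.

\emph{Case 2: $|Q|>\tau^2|e|$, and $Q$ is low because of a stopped window.} Then $a(x)>\tau^2|e|>|e|/\rho^{1/5}$. So \eqref{star} gives $d_\gamma(x)\ge\spn_\gamma(x)\ge\tau^2|e|/10$.

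\emph{Case 3: $|Q|>\tau^2|e|$, and $Q$ is low because of a rough window $T$.} Then $x\in201T$, and $|T|\ge\tau^2|e|/4$. By Lemma \ref{rough}, at least $\zeta|T|$ positions $z\in21T$ have $d_\gamma(z)>\zeta|T|/10$. If such a $z$ lies in $\tilde e\in\Gamma$, then either $\tilde e=e$, or $|\tilde e|=O(|T|/\delta)$ because $x\notin\Omega$. In both cases $d_\gamma(z)>\tau^3|\tilde e|$. By the Vitali covering lemma applied to the intervals $201T$, there are at least an absolute constant times $\zeta N$ such positions.

In each case, removing $O(\delta N)$ exceptions leaves the required number.
\end{proof}

\begin{lem}\label{pack}
Given weights $0\le y_e=O(L|e|)$ on the marks, the largest weight of a disjoint family of marks can be estimated to within $N/\rho$, with probability $0.99$. The number of inquiries and of weights used is bounded in terms of $\rho$.
\end{lem}
\begin{proof}
Deleting the marks which contain position $0$ changes the answer negligibly. Interval matrices are totally unimodular, so the answer is then the maximum of $\sum y_eu_e$ over vectors $u$ with entries in $[0,1]$ whose load $\Lambda(z)=\sum_{e\ni z}u_e$ is at most one everywhere. We claim that it is also the maximum, without the load constraint, of the concave function
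\[
\Phi(u)=\sum_ey_eu_e-\rho^3\sum_z(\Lambda(z)-1)_+ .
\]
To see this, order the marks by the largest power of two dividing both ends, from large to small. The load $\Lambda_e$ of the marks up to $e$ is constant on subintervals of $e$ of length at least $\tau|e|$. Decrease each $u_e$ by $\max_{z\in e}(\Lambda_e(z)-1)_+$, but not below zero. The result is feasible, as we see by looking at the last mark with a positive value over a given position. By (F4), the weight lost is $O(L\rho^2/\tau)\sum_z(\Lambda(z)-1)_+$, which proves the claim.

We use the standard bound for projected stochastic gradient ascent \cite{NJLS}. On a convex set of diameter $\Delta$ in a Euclidean space, with unbiased supergradients of norm at most $G$, the average of $k$ iterates is within $O(\Delta G/\sqrt k)$ of the maximum in expectation. We take the norm $\|u\|^2=\sum|e|u_e^2$. For a uniformly random $z_e\in e$, the numbers $y_e/|e|-\rho^3\mathbf 1[\Lambda(z_e)>1]$ form an unbiased supergradient, and $\Delta G=O(\rho^5N)$. So $k=\rho^{13}$ iterations suffice.

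By (F4), one coordinate of an iterate depends on at most $\rho^2$ coordinates of the previous one. It can therefore be computed with boundedly many inquiries. Finally, $\Phi$ at the average is a sum of bounded terms over the positions, which we estimate by sampling.
\end{proof}

We fix $c=\min\{c_0,\zeta/8\}$, and can now state the procedure.

\medskip
\noindent\textbf{Algorithm $\Est(\theta)$.}
\begin{enumerate}
\item If $\theta\ge1$, return $0$.
\item By sampling, conclude either that at least $\zeta n/4$ terms are blank, or that at most $\zeta n/2$ are. In the first case, make a $1$-call on all entries of $f$ with $B=8/\zeta$, and return $\theta_1$ times the result.
\item Otherwise, use the frame at stage $s$. Give each mark $e=[x,y)$ the weight $y_e=(Z_{s+1,e}(S(x),S(y))-g[e])_+$. Let $Y$ be an estimate of the total credit of $S$ plus the largest weight of a disjoint family of marks.
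\item Return $\theta_1(Y-cN/10)/\lfloor N/n\rfloor$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Accuracy.} In Step 2, the error is at most $\theta_1(1-\zeta/8)n\le\theta n$ by \eqref{call}.

In Step 3, the weights are known to within $O(|e|/\rho)$. Every disjoint family of marks gives a route, so $Y\le V_{\rm tot}+O(N/\rho)$. For the lower bound, use the family $\Gamma$, and apply Corollary \ref{full} to each of its members with $r=s+1$ and $t=\tau^3$. Recall that $R_{s+1}=1$. By Lemma \ref{gain}, the main error terms add up to at most $(1-c)N$. The other error terms, the loss of $\gamma$, and the expected contribution of the marks on which the corollary fails add up to $O(\delta N)$. So with probability at least $0.9$,
\[
V_{\rm tot}-(1-c/2)N\le Y-cN/10\le V_{\rm tot}.
\]
Since $(1+c/4)(1-c/2)<1-c/4$ and $N/n$ is large, the answer lies in $[\lis(f)-\theta n,\lis(f)]$.

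\emph{Cost.} Step 3 uses a bounded number of inquiries and full lists. An inquiry or list at a stage after $j$ uses directly at most $\rho_j^{O(1)}$ inquiries and lists of stage $j$. Since $\prod_{i\ge j}\rho_i\le\rho_j^2$, there are $\rho_j^{O(1)}$ of these in all. For $1\le j\le s$, each makes $\rho_{j-1}^{O(1)}=R_j^{O(1)}$ calls and estimates at stage $j$. So there are $R_j^{O(1)}$ $R_j$-calls, and each multiplies the compression by $R_j^{O(1)}$. There are also $O(1)$ $1$-calls, each multiplying it by a constant.

Repeating each call or estimate of stage $j$ a number of times logarithmic in $\rho_j$, and taking medians, does not change these bounds. By the union bound, all those actually used then meet their guarantees with probability at least $0.99$. This justifies the convention of Section \ref{sec:routes}, and the total failure probability is less than $1/3$.

Let $q(\theta,m)$ be the number of queries to the original input made at accuracy $\theta$ and compression $m$. It is zero for $\theta\ge1$. For an absolute constant $A$, we have shown that
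\[
q(\theta,m)\le A(m\ell/\theta)^A+\sum_{j=1}^sR_j^A\,q(R_j\theta,R_j^Am)+A\,q\big((1+c/8)\theta,Am\big).
\]
The numbers $R_s,R_{s-1},\dots$ are at least two and grow doubly exponentially. So we can choose a constant $K\ge A$ with
\[
\sum_jR_j^{A+A^2-K}+A^{1+A}(1+c/8)^{-K}\le\tfrac12 .
\]
By induction, $q(\theta,m)\le2A(m\ell)^A\theta^{-K}$.

Starting from $\theta=\epsilon$ and $m=1$, the recursion has depth $O(\log(1/\epsilon))$, and $m=\epsilon^{-O(1)}$ throughout. Each level multiplies the length of the sequence by $(\ell/\epsilon)^{O(1)}$. So we may take $\ell=O(\epsilon^{-1}\log n)$, where $n$ is the length of the original input. This gives the bound on the number of queries. All lists have size $(\ell/\epsilon)^{O(1)}$, and all computations on them take polynomial time. So the running time obeys a bound of the same form.
\end{proof}

\end{document}
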